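\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Angles and fields of hyperbolic Coxeter $n$-polyhedra, $n\geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every angle $\pi/m$ occurs in some hyperbolic Coxeter $3$-cube. We show that in dimensions $n\geq 4$ almost all of these angles occur in no finite-volume hyperbolic Coxeter polyhedron, arithmetic or not: only $O(x^\varepsilon)$ integers $m\leq x$ are possible. The reason is that the entries of the Gram matrix of any such polyhedron lie in a tower of number fields whose steps have degree bounded by an absolute constant. We also show that every such polyhedron has a facet from a fixed finite list, that the quasi-arithmetic ones have only finitely many trace fields, and that the number of polyhedra with $N$ facets is at most exponential in $N$.
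\end{abstract}

\section{Introduction}

A \textit{hyperbolic Coxeter polyhedron} is a convex polyhedron $\PP$ of finite volume in the hyperbolic space $\HH^n$ all of whose dihedral angles are integer submultiples of $\pi$. The reflections in its facets generate a lattice in $\mathrm{Isom}(\HH^n)$. For $n=2$ and $n=3$ these polyhedra are described by the theorems of Poincar\'e and Andreev. They do not exist for $n\geq 996$ \cite{Prokhorov}, a bound which recent preprints lower considerably \cite{GuoZheng,KolpakovLP}. In between, classifications are available only for special families.

One such family is that of $n$-cubes, classified by Jacquemet and Tschantz \cite{JT}. Their result displays a sharp change between dimensions $3$ and $4$. Many $3$-cubes come in families with \textit{free parameters}, that is, with angles $\pi/m$ where $m$ is arbitrarily large. In dimensions $4$ and $5$, hundreds of potential Coxeter matrices still have free parameters, but Gr\"obner basis computations eliminate all of them.

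It is natural to ask how much of this holds for all combinatorial types. Bogachev, Douba and Raimbault \cite{BDR} record two open questions for compact polyhedra of dimension $n\geq4$: can the dihedral angles be arbitrarily small, and can there be infinitely many trace fields? The available restrictions need extra hypotheses. In the arithmetic case there are finitely many commensurability classes \cite{ABSW,Nikulin07}. Compact quasi-arithmetic polyhedra have finitely many trace fields when $n\geq14$ (see \cite{DK,BDR}). Felikson and Tumarkin \cite{FT} bounded the angles of compact polyhedra with few pairs of disjoint facets, and Bredon \cite{Bredon} showed that $m\leq 6$ when $n\geq32$. For general polyhedra in low dimensions such as $n=4$ or $5$, we know of no earlier result which excludes a single angle $\pi/m$.

In this paper we obtain restrictions which need no hypothesis on the combinatorial type, on compactness or on arithmeticity. We order the facets by decreasing distance from an interior point, and we reconstruct the Gram matrix one facet at a time. A facet may be arbitrarily complicated. However, when its turn comes, its shape is pinned down by a polynomial system of bounded size whose coefficients are already known. Moreover, any small dihedral angle along it has already been computed.

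Our results are collected in the following theorem, in which $\varphi$ is Euler's function. Quasi-arithmeticity and pseudo-arithmeticity are recalled in Section~\ref{subsec outcome}.

\begin{theorem}[Angles and fields in dimensions $n\geq4$]\label{thm main}
There is an absolute constant $C$ such that the following statements hold for the hyperbolic Coxeter polyhedra $\PP\subset\HH^n$, $n\geq4$.
\begin{enumerate}
\item For each $\PP$, there is a tower of number fields $\QQ=K_0\subset K_1\subset\dots\subset K_r$ with $[K_{l+1}:K_l]\leq C$ for all $l$, such that $K_r$ contains all entries of the Gram matrix of $\PP$, and hence its trace field.
\item If $\pi/m$ is a dihedral angle of some $\PP$, then $\varphi(m)$ has no prime factor larger than $C$. Consequently, for every $\varepsilon>0$, only $O(x^\varepsilon)$ integers $m\leq x$ occur, and only $O((\log x)^C)$ primes up to $x$ divide an integer $m$ which occurs.
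\item Each $\PP$ has a facet isometric to a member of a fixed finite list of polyhedra.
\item The quasi-arithmetic polyhedra $\PP$ have only finitely many trace fields. If $\PP$ is quasi-arithmetic, or more generally pseudo-arithmetic, then each of its dihedral angles $\pi/m$ has $m\leq C$.
\item Up to isometry, at most $C^N$ polyhedra $\PP$ have $N$ facets.
\end{enumerate}
\end{theorem}

The Lambert cubes (see \cite{JT}) show that Parts 1, 2, 3 and 5 all fail for $n=3$, and Part 4 fails for $n=2$ \cite{DK}. The exponential order in Part 5 cannot be improved, in view of the constructions in \cite{Allcock,BDR}.

Part 4 answers both questions above for quasi-arithmetic polyhedra. For arbitrary polyhedra, Parts 1 and 2 exclude almost all angles and almost all field degrees, but they fall short of finiteness. For instance, we do not rule out the angles $\pi/2^k$. We make no attempt to compute $C$.

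The use of a farthest facet goes back to Nikulin \cite{Nikulin80}. Kolpakov \cite{KolpakovRA} recently combined it with packing bounds on spheres to obtain sharp dimension bounds for right-angled polyhedra. Lemma~\ref{lemma lower} below is their computation, applied to every facet in turn.

Since $n\leq995$ by \cite{Prokhorov}, it is enough to prove Theorem~\ref{thm main} in each dimension separately. From now on, $n\geq4$ is fixed and constants may depend on $n$.

\section{Hyperbolic Coxeter polyhedra and their stars}\label{sec stars}

We realize $\HH^n$ as the upper sheet of the hyperboloid $\ip{x}{x}=-1$ in $\RR^{n,1}$. Two faces are said to \textit{meet} if they have a common point in $\HH^n$. A common ideal vertex does not count.

\subsection{Hyperbolic Coxeter polyhedra}\label{subsec polyhedra}

Let $\PP=\{x\in\HH^n\mid\ip{x}{u_i}\leq0,\ i=1,\dots,N\}$ be a hyperbolic Coxeter polyhedron with facets $F_1,\dots,F_N$ and outward unit normals $u_1,\dots,u_N$. Its \textit{Gram matrix} is $G=(g_{ij})$, where $g_{ij}=\ip{u_i}{u_j}$. For a set $J$ of indices, $G^J$ denotes the corresponding principal submatrix. The \textit{trace field} of $\PP$ is generated by the traces of its reflection group in the adjoint representation. It is contained in the field generated by the $g_{ij}$, and it does not change on passing to a subgroup of finite index \cite{Vinberg71}.

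We use the following standard facts, for which we refer to \cite{Vinberg85}.
\begin{enumerate}
\item[(F1)] For $i\neq j$ one has $g_{ij}\leq0$. The facets $F_i$ and $F_j$ meet if and only if $g_{ij}>-1$. In this case they are \textit{adjacent}: their intersection is a \textit{ridge} (an $(n-2)$-face), and $g_{ij}=-\cos(\pi/m)$ for an integer $m\geq2$, the \textit{weight} of the ridge.
\item[(F2)] A face $Q$ of codimension $k$, other than an ideal vertex, lies in exactly $k$ facets, and their Gram matrix is positive definite. If $\dim Q\geq2$, then $Q$ is a finite-volume polyhedron with non-obtuse dihedral angles. It need not be a Coxeter polyhedron.
\item[(F3)] The \textit{Coxeter graph} of $\PP$ records the weights of the ridges, the pairs with $g_{ij}=-1$ (weight $\infty$), and the pairs with $g_{ij}<-1$ (dotted edges, which we leave unlabelled). The ideal vertices of $\PP$ correspond to the parabolic subgraphs with Gram matrix of rank $n-1$, and the other faces correspond to the elliptic subgraphs.
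\end{enumerate}

An edge of finite weight $m\geq7$ belongs to no parabolic graph, and it is a whole connected component of any elliptic graph containing it. Hence a ridge of weight $m\geq 7$ is compact, and any further facet meeting it is orthogonal to the two facets containing it. Such a ridge is therefore a compact Coxeter polyhedron in $\HH^{n-2}$.

We also need the uniqueness part of Andreev's theorem \cite{Andreev}.
\begin{enumerate}
\item[(F4)] If a combinatorial equivalence between two finite-volume polyhedra in $\HH^3$ with non-obtuse dihedral angles preserves these angles, then it is induced by an isometry.
\end{enumerate}

\subsection{Stars of faces}\label{subsec stars}

\begin{definition}
The \textit{star} $\St(Q)$ of a face $Q$ is the set of indices of the facets which meet $Q$. A set $A$ of indices is \textit{connected} if it is connected under adjacency of facets, and we write $\St(A)=\bigcup_{k\in A}\St(F_k)$.
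\end{definition}

The normals of a finite-volume polyhedron of dimension at least $2$ span the ambient vector space. By (F2), it follows that the vectors $u_j$, $j\in\St(Q)$, span $\RR^{n,1}$ whenever $\dim Q\geq2$.

Suppose that $J\cap J'$ contains a set $T$ indexing a basis of $\RR^{n,1}$. Then, for $j\in J$ and $k\in J'$,
\begin{equation}\label{eq glue}
g_{jk}=\sum_{s,t\in T}g_{js}\,\big((G^T)^{-1}\big)_{st}\,g_{tk},
\end{equation}
so that $G^{J\cup J'}$ can be computed from $G^J$ and $G^{J'}$.

\begin{definition}
The sets $J_1,\dots,J_r$ \textit{determine} $J$ if $G^J$ can be computed from $G^{J_1},\dots,G^{J_r}$ by repeated use of (\ref{eq glue}).
\end{definition}

In this situation, a field which contains the entries of all $G^{J_l}$ contains those of $G^J$. Furthermore, a second polyhedron with the same matrices $G^{J_l}$ has the same matrix $G^J$, because $n+1$ vectors form a basis exactly when their Gram matrix is invertible.

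\begin{lemma}\label{lemma glue}
\begin{enumerate}
\item If $A$ is connected, then the sets $\St(F_k)$, $k\in A$, determine $\St(A)$.
\item If $Q$ is a face of dimension at least $3$, then the stars of its $3$-faces determine $\St(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stars of two adjacent facets both contain the star of their common ridge. This ridge has dimension $n-2\geq2$, so its star contains the index set of a basis. The first assertion follows by adding the elements of $A$ one at a time.

If $\dim Q\geq4$, then $\St(Q)$ is the union of the stars of the facets of $Q$. These facets are connected to each other through faces of dimension $\dim Q-2\geq2$. The same argument and induction on $\dim Q$ give the second assertion.
\end{proof}

Let $Q$ be a $3$-face, and let $S$ index the facets containing it. The $2$-faces of $Q$ are indexed by $\St(Q)\setminus S$. For $j$ in this set, let $u_j'$ be the orthogonal projection of $u_j$ to the span of the $u_s$, $s\in S$. Then $u_j=u_j'+\lambda_jv_j$, where $v_j$ is the corresponding unit normal of $Q$, and
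\begin{equation}\label{eq face}
g_{jk}=\ip{u_j'}{u_k'}+\lambda_j\lambda_k\ip{v_j}{v_k},\qquad \lambda_j=\sqrt{1-\ip{u_j'}{u_j'}}>0.
\end{equation}
The products $\ip{u_j'}{u_k'}$ are rational functions of the entries $g_{sl}$ with $s\in S$ and $l\in\St(Q)$. The off-diagonal ones among these entries belong to ridges which meet $Q$. The same is true of $g_{jk}$ when the faces $j$ and $k$ of $Q$ share an edge.

\begin{lemma}\label{lemma local}
For a facet $F$ of $\PP$, the matrix $G^{\St(F)}$ depends only on the combinatorial type of $F$ and on the weights of the ridges which meet $F$.
\end{lemma}

\begin{proof}
Let $Q$ be a $3$-face of $F$. By (\ref{eq face}), the given data determine the dihedral angles of $Q$. By (F4) they determine all products $\ip{v_j}{v_k}$, and by (\ref{eq face}) again they determine $G^{\St(Q)}$. Now apply Part 2 of Lemma~\ref{lemma glue}.
\end{proof}

\section{Ordering the facets}\label{sec order}

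Fix a point $p$ in the interior of $\PP$. The \textit{height} of $F_i$ is $h_i=-\ip{p}{u_i}>0$. It is the hyperbolic sine of the distance from $p$ to the hyperplane of $F_i$. We label the facets so that
\[h_1\geq h_2\geq\dots\geq h_N.\]
In this section we establish two properties of this labelling and draw their first consequences.

\subsection{Lower neighbours}\label{subsec lower}

Call two distinct indices $i$ and $j$ \textit{neighbours} if $g_{ij}\geq-1$. In particular, adjacent facets are neighbours.

\begin{lemma}\label{lemma lower}
Each index $i$ has fewer than $5^n$ neighbours $j>i$.
\end{lemma}

\begin{proof}
Let $q=(p+h_iu_i)/\sqrt{1+h_i^2}$, so that $\ip{q}{q}=-1$ and $\ip{q}{u_i}=0$. Put $t_j=-\ip{q}{u_j}$. Then $t_i=0$, and every neighbour $j>i$ satisfies
\[0<t_j=\frac{h_j-h_ig_{ij}}{\sqrt{1+h_i^2}}\leq\frac{2h_i}{\sqrt{1+h_i^2}}<2.\]
For these indices and for $j=i$, write $u_j=t_jq+\sqrt{1+t_j^2}\,e_j$, where $e_j$ is a unit vector in the Euclidean space $q^\perp\cong\RR^n$. For $j\neq k$, the inequality $g_{jk}\leq0$ gives
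\[\ip{e_j}{e_k}\leq\frac{t_jt_k}{\sqrt{(1+t_j^2)(1+t_k^2)}}<\frac45.\]
Hence the $e_j$ are at mutual distances larger than $1/2$. The balls of radius $1/4$ around them are disjoint and lie in a ball of radius $5/4$, so there are at most $5^n$ of them.
\end{proof}

\subsection{Small dihedral angles}\label{subsec small}

Two facets at a very small angle bound a thin wedge. The next result says that this wedge has to be closed off by very high facets.

\begin{proposition}\label{prop wedge}
There is an integer $m_0=m_0(n)\geq7$ with the following property. If the ridge $R=F_a\cap F_b$ has weight $m\geq m_0$, then there is a connected set $A$ such that $a,b\in\St(A)$ and
\[h_c>h_j\quad\text{for all }c\in A\text{ and all }j\in\St(R).\]
\end{proposition}

\begin{proof}
Since $n-2\geq2$, the covolumes of lattices in $\mathrm{Isom}(\HH^{n-2})$ are bounded away from zero \cite{KM}. Thus there is $\delta=\delta(n)>0$ such that no Coxeter polyhedron in $\HH^{n-2}$ lies in a ball of radius $3\delta$. Choose $m_0\geq7$ so that
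\begin{equation}\label{eq m0}
\sqrt{r^2-1}-\frac{r}{\cosh\delta}\geq e^{2\delta}\quad\text{for all }r\geq\frac{m_0}{2\pi}.
\end{equation}

Let $E$ be the Euclidean plane spanned by $u_a$ and $u_b$. In this proof we decompose vectors as $x=x'+x''$, with $x'\in E$ and $x''\in E^\perp$. The ridge $R$ is a compact Coxeter polyhedron in $\HH^{n-2}=\HH^n\cap E^\perp$. Write $p''=\kappa\hat p$, with $\hat p\in\HH^{n-2}$ and $\kappa=\sqrt{1+|p'|^2}>|p'|$, and put
\[D=\max_{x\in R}d(\hat p,x)\geq3\delta.\]
If $F_j$ contains a point $x\in R$, then
\begin{equation}\label{eq low}
h_j<\cosh d(p,x)=\kappa\cosh d(\hat p,x)\leq\kappa\cosh D.
\end{equation}

We now construct $A$. The orthogonal projections to $\HH^{n-2}$ of the faces of $\PP$ of dimension at most $n-3$, ideal vertices included, form a set of measure zero. Choose a point $y$ outside this set, in the relative interior of $R$, with $d(\hat p,y)\geq D-\delta$. Consider
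\[\Pi=\{w\in E\mid\ip{y+w}{u_j}\leq0\text{ for all }j\}.\]
Since $\PP$ has finite volume, $|w|\leq1$ on $\Pi$. Hence $\Pi$ is a convex polygon. It has a vertex at $0$, and the two sides at this vertex are defined by $u_a$ and $u_b$. Let $A$ consist of one defining index for each of the remaining sides. By the choice of $y$, no point of $\Pi$ represents an ideal point of $\PP$, so consecutive sides are defined by adjacent facets. Thus $A$ is connected and $a,b\in\St(A)$.

It remains to estimate $h_c$ for $c\in A$. There is $w\in\Pi$ with $\ip{y+w}{u_c}=0$, whereas $\ip{y}{u_c}<0$. Hence $u_c'\neq0$, which means that $g_{ac}$ and $g_{bc}$ are not both zero. By (F1), $g_{ac}+g_{bc}\leq-1/2$. Since $|u_a+u_b|=2\sin(\pi/2m)\leq\pi/m$, we obtain
\[r:=|u_c'|\geq\frac{m}{2\pi}>1.\]
So $u_c''$ is timelike. As $\ip{y}{u_c''}<0$, we have $u_c''=\sqrt{r^2-1}\,z$ for a point $z\in\HH^{n-2}$. The equation $\ip{y+w}{u_c}=0$ now reads
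\[\sqrt{r^2-1}\,\cosh d(y,z)=\ip{w}{u_c'}\leq r.\]
By (\ref{eq m0}), this forces $d(y,z)\leq\delta$. Therefore $t:=d(\hat p,z)\geq D-2\delta\geq\delta$, and
\begin{align*}
h_c&=\kappa\sqrt{r^2-1}\,\cosh t-\ip{p'}{u_c'}
\geq\kappa\cosh t\left(\sqrt{r^2-1}-\frac{r}{\cosh\delta}\right)\\
&\geq\kappa\,e^{2\delta}\cosh t\geq\kappa\cosh D.
\end{align*}
Together with (\ref{eq low}), this gives the claim.
\end{proof}

We call a weight \textit{large} if it is finite and at least $m_0$. We shall use Proposition~\ref{prop wedge} in the following form.

\begin{corollary}\label{cor large}
If a ridge $F_a\cap F_b$ of large weight meets $F_i$, then $a,b\in\St(A)$ for some connected set $A\subset\{1,\dots,i-1\}$. In particular, no ridge of large weight meets $F_1$.
\end{corollary}

\subsection{First outcome}\label{subsec outcome}

\subsubsection{The highest facet}

By Lemma~\ref{lemma lower}, the facet $F_1$ has fewer than $5^n$ facets of its own, so it has one of finitely many combinatorial types. By Corollary~\ref{cor large}, all ridges meeting $F_1$ have weight less than $m_0$. Lemma~\ref{lemma local} now yields the following statement.

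\begin{proposition}\label{prop list}
The matrix $G^{\St(F_1)}$ belongs to a finite set which does not depend on $\PP$ or on $p$.
\end{proposition}

This matrix determines $F_1$ up to isometry, which proves Part 3 of Theorem~\ref{thm main}.

\subsubsection{Quasi-arithmetic and pseudo-arithmetic polyhedra}

Let $W$ be the reflection group of $\PP$. Following Emery and Mila \cite{EM}, we call $\PP$ \textit{pseudo-arithmetic} if a finite-index subgroup $W_0$ of $W$ lies in $\mathbf G(k')$, where
\begin{itemize}
\item $k\subset k'\subset\RR$ are totally real number fields, and $k'$ is generated over $k$ by square roots of elements of $k$;
\item $\mathbf G$ is a $k$-group with $\mathbf G(\RR)=\mathrm{Isom}(\HH^n)$, which is compact at all other real places of $k$.
\end{itemize}
If one can take $k'=k$, then $\PP$ is \textit{quasi-arithmetic}. In both cases the trace field is contained in $k'$.

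Let $\PP$ be pseudo-arithmetic, and let $L$ be the field generated by the entries of $G^{\St(F_1)}$. We claim that $k\subset L$.

Let $W_1\subset W$ be generated by the reflections indexed by $\St(F_1)$. Their normals span $\RR^{n,1}$, so $W_1$ fixes no point of $\HH^n\cup\partial\HH^n$. Being discrete, $W_1$ contains a loxodromic element $\gamma$, and after taking a power we may assume that $\gamma\in W_0$. In a basis chosen among these normals, $\gamma$ has entries in $L$. Thus the numbers $\mathrm{tr}\,\mathrm{Ad}(\gamma^l)$, $l\geq1$, form an unbounded subset of $L$. An automorphism of $\CC$ which is non-trivial on $k$ maps $\mathbf G(k')$ into a compact group, so it maps these traces to a bounded set and cannot fix $L$ pointwise. This proves the claim.

By Proposition~\ref{prop list} there are finitely many fields $L$. Each is finitely generated, so it contains finitely many number fields. This leaves finitely many fields $k$, and hence finitely many trace fields in the quasi-arithmetic case.

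Let $e$ bound the degrees of the fields $k$, and let $\pi/m$ be a dihedral angle of $\PP$. The trace field contains $\cos(2\pi/m)$, hence so does $k'$. The Galois group of $k(\cos(2\pi/m))$ over $k$ is therefore a subgroup of $(\ZZ/m\ZZ)^\times/\{\pm1\}$ of index at most $e$ and exponent at most $2$. So the exponent of $(\ZZ/m\ZZ)^\times$ divides $4\cdot e!$, which bounds $m$. This proves Part 4 of Theorem~\ref{thm main}.

\begin{remark}
Gluings of arithmetic pieces are pseudo-arithmetic \cite{EM}, so such constructions cannot produce arbitrarily small dihedral angles when $n\geq4$. On the other hand, there are Coxeter $4$-polyhedra which are not pseudo-arithmetic \cite{KolpakovPA}.
\end{remark}

\subsubsection{Free parameters and the number of polyhedra}

The \textit{truncated graph} of $\PP$ is its Coxeter graph with every large weight replaced by the symbol $\bigstar$. It plays the role of the potential matrices with free parameters in \cite{JT}. The next result shows, for all combinatorial types at once, that these parameters are never free when $n\geq4$.

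\begin{proposition}\label{prop truncated}
Two hyperbolic Coxeter $n$-polyhedra with the same truncated graph are isometric.
\end{proposition}

\begin{proof}
Let $\PP$ and $\PP'$ be such polyhedra. Since $m_0\geq7$, they have the same elliptic and parabolic subgraphs, and hence the same combinatorial type by (F3). Label the facets of both according to the heights in $\PP$. We show by induction on $i$ that they have the same matrix $G^{\St(F_i)}$.

Let $F_a\cap F_b$ be a ridge meeting $F_i$. If its weight is not large, it is the same in $\PP$ and $\PP'$ by hypothesis. If it is large, then $g_{ab}$ is the same in both, by Corollary~\ref{cor large}, Part 1 of Lemma~\ref{lemma glue} and the induction hypothesis. Lemma~\ref{lemma local} completes the induction step.

Finally, Part 1 of Lemma~\ref{lemma glue} with $A=\{1,\dots,N\}$ shows that the two Gram matrices coincide.
\end{proof}

In order to count truncated graphs, we use two results on separators.
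\begin{itemize}
\item Suppose that no point of $\RR^d$ lies in more than $s$ of $N$ given balls. Then one can remove $O(s^{1/d}N^{1-1/d})$ nodes from their intersection graph and split the rest into two parts, each with at most $\frac{d+1}{d+2}N$ nodes, with no edge between them \cite{MTTV}.
\item Suppose that a class of graphs is closed under taking subgraphs and has such balanced separators of size $O(N^c)$, with $c<1$. Then its members with $N$ nodes can be encoded, up to isomorphism, by $O(N)$ bits \cite{BBK}.
\end{itemize}

To the index $j$ we associate the closed spherical cap $\{\ip{x}{u_j}\geq0\}$ in $\partial\HH^n$. Two caps intersect exactly when their indices are neighbours. By Lemma~\ref{lemma lower}, applied to the smallest index involved, no point lies in more than $5^n$ caps. After removing the caps which contain some fixed point and projecting stereographically from it, we obtain balls in $\RR^{n-1}$. Hence the graphs of the neighbour relation, and all their subgraphs, have balanced separators of size $O(N^{1-1/(n-1)})$. So there are $2^{O(N)}$ such graphs with $N$ nodes.

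By Lemma~\ref{lemma lower}, each of them has fewer than $5^nN$ edges. The truncated graph is obtained by assigning to each edge one of the $m_0$ symbols $2,\dots,m_0-1,\bigstar,\infty$. Thus there are $2^{O(N)}$ truncated graphs, and Proposition~\ref{prop truncated} gives Part 5 of Theorem~\ref{thm main}.

\section{From Coxeter graphs to Gram matrices}\label{sec gram}

The proof of Proposition~\ref{prop truncated} recovers the stars one after the other by means of Andreev's theorem. This alone gives no control on the field, since a $3$-face may have arbitrarily many faces. We now show that each entry is the solution of a system of bounded size over the entries found before.

\subsection{An algebraic degree bound}\label{subsec degree}

Andreev's theorem only concerns real solutions, so we use real quantifier elimination.

\begin{lemma}\label{lemma degree}
Given $f,f_1,\dots,f_r\in\ZZ[x_1,\dots,x_s]$, there is a constant $d$ with the following property. For $t\in\RR^r$, let $Z_t=\{x\in\RR^s\mid f_l(x)=t_l,\ l=1,\dots,r\}$. If $f$ takes a constant value $y$ on a non-empty open subset of $Z_t$, then $y$ is algebraic of degree at most $d$ over $\QQ(t_1,\dots,t_r)$.
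\end{lemma}

\begin{proof}
The set $Y$ of pairs $(t,y)$ as in the statement is defined by a first-order formula with integer coefficients. By the Tarski--Seidenberg theorem \cite[Chapters 1 and 5]{BCR}, it is a Boolean combination of sign conditions on finitely many polynomials $q_1,\dots,q_l\in\ZZ[t,y]$. Let $d$ bound their degrees.

Fix $t$. The fibre $Y_t$ is countable, because distinct values are taken on disjoint non-empty open subsets of $Z_t$. Let $y\in Y_t$. If $y$ were not a root of any non-zero polynomial among the $q_j(t,\cdot)$, then all their signs would be constant near $y$, and $Y_t$ would contain an interval. So $y$ is a root of one of them.
\end{proof}

\subsection{Dimension 3}\label{subsec dim3}

In this subsection, $Q\subset\HH^3$ is any finite-volume polyhedron with non-obtuse dihedral angles, with outward unit normals $v_j\in\RR^{3,1}$. Each vertex of $Q$ lies in three or four faces. In the latter case it is ideal, its link is a rectangle, and the normals of opposite faces at this vertex have product $-1$.

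\begin{lemma}\label{lemma rigid}
Let $w_j$ be unit vectors sufficiently close to the $v_j$. Suppose that $\ip{w_j}{w_k}=\ip{v_j}{v_k}$ for all pairs of adjacent faces, and for at least one pair of opposite faces at each $4$-valent vertex. Then $\ip{w_j}{w_k}=\ip{v_j}{v_k}$ for all $j$ and $k$.
\end{lemma}

\begin{proof}
Consider a $4$-valent vertex with faces $1,2,3,4$ in cyclic order, and suppose that $\ip{w_1}{w_3}=-1$. Then $w_1+w_3$ is a non-zero null vector orthogonal to $w_1,\dots,w_4$. So the four perturbed planes still pass through a common ideal point. At a $3$-valent vertex, the Gram matrix of the three normals is unchanged, so the perturbed vertex is ordinary or ideal according as the original one is.

Viewing $Q$ as a Euclidean polytope in the Klein model, we see that the $w_j$ bound a finite-volume polyhedron with the same combinatorial type and the same dihedral angles as $Q$. The claim follows from (F4).
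\end{proof}

Let $B$ be a set of faces of $Q$. By a \textit{component} we mean a connected component $A$, under adjacency, of the set of faces outside $B$. We denote by $A^+$ the set of faces which belong to $A$ or are adjacent to a face in $A$. Notice that $A^+\subset A\cup B$, and that the normals indexed by $A^+$ span $\RR^{3,1}$.

\begin{proposition}\label{prop dim3}
For each integer $b$ there is a constant $d(b)$ with the following property. Let $B$ be a set of at most $b$ faces of a polyhedron $Q$ as above. Let $\KK\subset\CC$ be a field which contains $\ip{v_j}{v_k}$ whenever
\begin{enumerate}
\item[(i)] $j$ and $k$ are adjacent faces in $B$, or
\item[(ii)] $j,k\in A^+$ for some component $A$.
\end{enumerate}
Then every product $\ip{v_j}{v_k}$ is algebraic of degree at most $d(b)$ over $\KK$.
\end{proposition}

\begin{proof}
Fix two faces $j_0$ and $k_0$. We \textit{mark} at most $2^b+2$ components as follows. Mark the components containing $j_0$ or $k_0$, if there are any. In addition, for each subset of $B$ of the form $A^+\cap B$, mark one component giving rise to it.

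Let $J$ consist of $B$, of $j_0$ and $k_0$, and, for each marked component $A$, of four faces in $A^+$ with linearly independent normals. The size of $J$ is bounded in terms of $b$. Consider unknown vectors $w_j\in\RR^{3,1}$, $j\in J$, subject to the equations
\begin{equation}\label{eq system}
\ip{w_j}{w_k}=\ip{v_j}{v_k}
\end{equation}
for the following pairs, the case $j=k$ included:
\begin{itemize}
\item $j,k\in B$ with $\ip{v_j}{v_k}\geq-1$;
\item $j,k\in J\cap A^+$ for a marked component $A$.
\end{itemize}
A pair of the first kind has product $\pm1$ or consists of adjacent faces, since $Q$ has non-obtuse angles. So all right-hand sides lie in $\KK$.

Let $(w_j)_{j\in J}$ be a real solution close to $(v_j)_{j\in J}$. We extend it to all faces of $Q$. For a marked component $A$, the vectors $v_j$, $j\in J\cap A^+$, span $\RR^{3,1}$ and have the same Gram matrix as the corresponding $w_j$. Hence there is a unique $\phi_A\in\mathrm O(3,1)$ with $w_j=\phi_Av_j$ for these $j$, and $\phi_A$ is close to the identity. For an unmarked component $A$, put $\phi_A=\phi_{A_1}$, where $A_1$ is a marked component with $A_1^+\cap B=A^+\cap B$. Now define $w_j=\phi_Av_j$ for every component $A$ and every $j\in A$. This agrees with the vectors already given, and
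\[w_j=\phi_Av_j\quad\text{for every component }A\text{ and every }j\in A^+.\]

We check the hypotheses of Lemma~\ref{lemma rigid}. Two adjacent faces lie both in $B$ or both in some $A^+$, so their product is preserved. If all four faces at a $4$-valent vertex lie in $B$, then the products of opposite faces are preserved by (\ref{eq system}). Otherwise one of the four lies in a component $A$, and the two faces next to it form an opposite pair contained in $A^+$.

Lemma~\ref{lemma rigid} thus gives $\ip{w_{j_0}}{w_{k_0}}=\ip{v_{j_0}}{v_{k_0}}$. In other words, the polynomial $\ip{w_{j_0}}{w_{k_0}}$ is constant on a neighbourhood of $(v_j)_{j\in J}$ in the real solution set of (\ref{eq system}). For given $b$ there are only finitely many possibilities, up to relabelling, for this polynomial and for the left-hand sides of (\ref{eq system}). Lemma~\ref{lemma degree} provides the constant $d(b)$.
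\end{proof}

\subsection{Higher dimensions}\label{subsec higher}

We return to the Coxeter polyhedron $\PP\subset\HH^n$, with facets labelled by decreasing height. Put
\[C=\max\{m_0,\,d(5^n)\}.\]
Let $\KK$ be the set of complex numbers which lie in some tower $\QQ=K_0\subset\dots\subset K_r$ with all steps of degree at most $C$. One such tower can be stacked on top of another by taking composita, and this does not increase the degrees of the steps. Hence $\KK$ is a field, each finite subset of $\KK$ lies in a single tower, and $\KK$ contains every complex number of degree at most $C$ over $\KK$. In particular, $\KK$ is closed under square roots and contains $\cos(\pi/m)$ for $m<m_0$.

\begin{proposition}\label{prop tower}
For $i=1,\dots,N$, the entries of $G^{\St(F_i)}$ lie in $\KK$.
\end{proposition}

\begin{proof}
Assume that the claim holds for all indices smaller than $i$. By Part 1 of Lemma~\ref{lemma glue},
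\begin{equation}\label{eq known}
G^{\St(A)}\text{ has entries in }\KK\text{ for every connected }A\subset\{1,\dots,i-1\}.
\end{equation}
It follows that $g_{ab}\in\KK$ for every ridge $F_a\cap F_b$ which meets $F_i$. Indeed, this holds by the choice of $C$ if the weight is not large, and by Corollary~\ref{cor large} and (\ref{eq known}) if it is large.

Let $Q$ be a $3$-face of $F_i$. Every ridge which meets $Q$ also meets $F_i$. So the numbers $\ip{u_j'}{u_k'}$ and $\lambda_j$ in (\ref{eq face}) lie in $\KK$, and for any two faces $j,k$ of $Q$,
\begin{equation}\label{eq equiv}
g_{jk}\in\KK\iff\ip{v_j}{v_k}\in\KK.
\end{equation}

Let $B$ be the set of faces of $Q$ with index larger than $i$. These indices are neighbours of $i$, so $|B|<5^n$ by Lemma~\ref{lemma lower}. Condition (i) of Proposition~\ref{prop dim3} holds by (\ref{eq equiv}), because adjacent faces of $Q$ come from a ridge meeting $F_i$. A component $A$ consists of indices smaller than $i$, it is connected in $\PP$, and $A^+\subset\St(A)$. So Condition (ii) holds by (\ref{eq known}) and (\ref{eq equiv}).

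By Proposition~\ref{prop dim3}, all products $\ip{v_j}{v_k}$ have degree at most $C$ over $\KK$, and therefore lie in $\KK$. By (\ref{eq equiv}), the entries of $G^{\St(Q)}$ lie in $\KK$. This holds for each $3$-face $Q$ of $F_i$, and Part 2 of Lemma~\ref{lemma glue} completes the induction.
\end{proof}

Applying Part 1 of Lemma~\ref{lemma glue} to $A=\{1,\dots,N\}$, we find that all entries of $G$ lie in $\KK$. This proves Part 1 of Theorem~\ref{thm main}.

Call a positive integer \textit{smooth} if it has no prime factor larger than $C$. The degree of a number field contained in $\KK$ divides the degree of a tower, so it is smooth. If $\pi/m$ is a dihedral angle of $\PP$ with $m\geq3$, then $\KK$ contains $\cos(2\pi/m)$, which has degree $\varphi(m)/2$. Hence $\varphi(m)$ is smooth.

It follows that every prime factor of $m$ belongs to the set $\Lambda$ of primes $\ell$ such that $\ell-1$ is smooth. There are $O((\log x)^C)$ smooth integers up to $x$, and so the same bound holds for $\Lambda$. Moreover, for each $\varepsilon>0$,
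\[\sum_{\ell\in\Lambda}\ell^{-\varepsilon}\leq\sum_{k\text{ smooth}}k^{-\varepsilon}=\prod_{\substack{q\leq C\\ q\text{ prime}}}\frac1{1-q^{-\varepsilon}}<\infty.\]
Hence the product $\prod_{\ell\in\Lambda}(1-\ell^{-\varepsilon})^{-1}$ converges, say to $M_\varepsilon$. It equals the sum of $m^{-\varepsilon}$ over all integers $m$ whose prime factors lie in $\Lambda$. So at most $M_\varepsilon x^\varepsilon$ of these integers are less than or equal to $x$. This proves Part 2, and with it the whole of Theorem~\ref{thm main}.

\begin{remark}
The field $\KK$ is stable under all automorphisms of $\CC$. Thus the Galois group of the normal closure of the trace field also has smooth order. Since the trace field is a commensurability invariant, this restriction applies to every lattice in $\mathrm{Isom}(\HH^n)$, $n\geq4$, which is commensurable with a reflection group.
\end{remark}

\begin{remark}
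The argument bounds the degree of each step of the tower, but not the number of steps. A bound on the degree of the trace field which does not depend on $\PP$ would bound all weights, and this remains open.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABSW} I.~Agol, M.~Belolipetsky, P.~Storm and K.~Whyte. Finiteness of arithmetic hyperbolic reflection groups. \textit{Groups Geom. Dyn.}, 2:481--498, 2008.

\bibitem{Allcock} D.~Allcock. Infinitely many hyperbolic Coxeter groups through dimension 19. \textit{Geom. Topol.}, 10:737--758, 2006.

\bibitem{Andreev} E.~M.~Andreev. On convex polyhedra in Lobachevskii spaces. \textit{Math. USSR-Sb.}, 10:413--440, 1970; On convex polyhedra of finite volume in Lobachevskii space. \textit{Math. USSR-Sb.}, 12:255--259, 1970.

\bibitem{BBK} D.~K.~Blandford, G.~E.~Blelloch and I.~A.~Kash. Compact representations of separable graphs. In \textit{Proc. 14th ACM-SIAM Symposium on Discrete Algorithms}, 679--688, 2003.

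\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy. \textit{Real Algebraic Geometry}. Springer, 1998.

\bibitem{BDR} N.~Bogachev, S.~Douba and J.~Raimbault. Infinitely many commensurability classes of compact Coxeter polyhedra in $\HH^4$ and $\HH^5$. \textit{Adv. Math.}, 448:109705, 2024.

\bibitem{Bredon} N.~Bredon. On ADEG-polyhedra in hyperbolic spaces. arXiv:2507.05153, 2025.

\bibitem{DK} E.~Dotti and A.~Kolpakov. Infinitely many quasi-arithmetic maximal reflection groups. \textit{Proc. Amer. Math. Soc.}, 150, 2022.

\bibitem{EM} V.~Emery and O.~Mila. Hyperbolic manifolds and pseudo-arithmeticity. \textit{Trans. Amer. Math. Soc. Ser. B}, 8:277--295, 2021.

\bibitem{FT} A.~Felikson and P.~Tumarkin. Essential hyperbolic Coxeter polytopes. \textit{Israel J. Math.}, 199:113--161, 2014.

\bibitem{GuoZheng} L.~Guo and F.~Zheng. Dimension bounds for finite-volume hyperbolic Coxeter polytopes. arXiv:2611.01795, 2026.

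\bibitem{JT} M.~Jacquemet and S.~T.~Tschantz. All hyperbolic Coxeter $n$-cubes. \textit{J. Combin. Theory Ser. A}, 158:387--406, 2018.

\bibitem{KM} D.~A.~Kazhdan and G.~A.~Margulis. A proof of Selberg's hypothesis. \textit{Mat. Sb.}, 75:163--168, 1968.

\bibitem{KolpakovRA} A.~Kolpakov. Sharp dimension bounds for right-angled hyperbolic polytopes. arXiv:2610.38900, 2026.

\bibitem{KolpakovPA} A.~Kolpakov. Non-pseudo-arithmetic hyperbolic 4-manifolds. arXiv:2611.05795, 2026.

\bibitem{KolpakovLP} A.~Kolpakov. Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes. arXiv:2611.31913, 2026.

\bibitem{MTTV} G.~L.~Miller, S.-H.~Teng, W.~Thurston and S.~A.~Vavasis. Separators for sphere-packings and nearest neighbor graphs. \textit{J. ACM}, 44:1--29, 1997.

\bibitem{Nikulin80} V.~V.~Nikulin. On arithmetic groups generated by reflections in Lobachevsky spaces. \textit{Math. USSR-Izv.}, 16:573--601, 1981.

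\bibitem{Nikulin07} V.~V.~Nikulin. Finiteness of the number of arithmetic groups generated by reflections in Lobachevsky spaces. \textit{Izv. Math.}, 71:53--56, 2007.

\bibitem{Prokhorov} M.~N.~Prokhorov. The absence of discrete reflection groups with noncompact fundamental polyhedron of finite volume in Lobachevsky space of large dimension. \textit{Math. USSR-Izv.}, 28:401--411, 1987.

\bibitem{Vinberg71} E.~B.~Vinberg. Rings of definition of dense subgroups of semisimple linear groups. \textit{Math. USSR-Izv.}, 5:45--55, 1971.

\bibitem{Vinberg85} E.~B.~Vinberg. Hyperbolic reflection groups. \textit{Russian Math. Surveys}, 40:31--75, 1985.

\end{thebibliography}

\end{document}
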